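\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,xcolor}
\usepackage[framemethod=tikz]{mdframed}
\usepackage[colorlinks]{hyperref}

\newcommand{\congest}{\ensuremath{\mathsf{CONGEST}}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\hO}{\widehat{O}}
\newcommand{\Refine}{\textsc{Refine}}
\newmdenv[hidealllines=true,backgroundcolor=gray!25]{graybox}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title{Exact Shortest Paths in Constant Diameter Networks:\\
Breaking the $\sqrt{n}$ Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
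In $n$-node networks of constant diameter $D\ge 2$, the fastest known \congest\
algorithms for exact single-source shortest paths (SSSP), and even for directed
reachability, take $\tO(\sqrt n)$ rounds. The lower bound of Das Sarma et al.\
(STOC 2011) is only $\widetilde\Omega(n^{1/2-1/(2D-2)})$. For minimum spanning
trees, the corresponding gap was closed by the low-congestion shortcuts of Kogan
and Parter (PODC 2021). For reachability, Chechik and Mukhtar (DISC 2019) showed
that $\widetilde\Omega(\sqrt n)$ rounds are necessary already at $D=2$ if each
node must send the same message to all its neighbors.

We show that in the \congest\ model there is no constant diameter at which
$\sqrt n$ rounds are necessary. For every constant $D\ge2$, we compute exact SSSP
in directed graphs with non-negative weights in $n^{1/2-1/(8D+2)+o(1)}$ rounds.
The round complexity of the problem is therefore $n^{1/2-\Theta(1/D)}$. The
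algorithm uses the edge sampling of Kogan and Parter to search a directed hopset
that is too large to be broadcast.
\end{abstract}

\section{Introduction}
Computing distances from a single source is one of the basic global problems of the
\congest\ model \cite{Pel00}. The network is an undirected $n$-node graph $G=(V,E)$
whose nodes initially know only their identifiers and their local input. In each
synchronous round, a node may send a separate $O(\log n)$-bit message over each
incident edge. We study the following form of the problem.

\begin{graybox}
\begin{defn}[Exact SSSP]
The input is a source $s$ and a digraph $\vec G$ on $V$, each of whose arcs runs
along an edge of $G$. Every arc $e$ has an integer weight $0\le w(e)\le\poly(n)$,
known to its endpoints. Each node $v$ must output its distance $\dist(s,v)$ in
$\vec G$ and its parent in a shortest path tree. \emph{Single-source reachability}
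asks only whether $\dist(s,v)<\infty$.
\end{defn}
\end{graybox}
Communication is always bidirectional, and $D$ denotes (a bound on) the unweighted
diameter of $G$.

Elkin \cite{Elk17} gave the first sublinear algorithm for exact SSSP. After an
improvement by Ghaffari and Li \cite{GL18}, Forster and Nanongkai \cite{FN18}
obtained\footnote{$\tO(\cdot)$ and $\widetilde\Omega(\cdot)$ suppress
polylogarithmic factors, and $\hO(\cdot)$ suppresses $n^{o(1)}$ factors. W.h.p.\
means with probability $1-n^{-c'}$ for any desired constant $c'$.}
$\tO(\sqrt{nD})$ rounds. Later work improved the dependence on $D$ \cite{CM20},
leading to the bound $\tO(\sqrt n+D+n^{2/5+o(1)}D^{2/5})$ of Cao and Fineman
\cite{CF23} and Rozho\v{n} et al.\ \cite{RHM23}. Reachability has a similar history
\cite{Nan14,GU15,JLS19}. All of these bounds are at least $\sqrt n$, which is
unavoidable up to logarithmic factors once $D=\Omega(\log n)$ \cite{Elk04,DHK12}.

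For constant diameter the known lower bounds are polynomially weaker. For even
$D\ge4$, Das Sarma et al.\ \cite{DHK12} proved that SSSP requires
$\widetilde\Omega(n^{1/2-1/(2D-2)})$ rounds, and the same bound holds for minimum
spanning trees (MST). For MST this is the truth. Working with the low-congestion
shortcuts of Ghaffari and Haeupler \cite{GH16}, Kitamura et al.\ \cite{KKOI19}
matched the lower bound for $D\in\{3,4\}$, and Kogan and Parter \cite{KP21} matched
it for all constant $D$. Their shortcuts also speed up \emph{approximate} distance
computation in \emph{undirected} graphs \cite{HL18,ZGY22}.

No such gain has been available for exact distances or for directed graphs. Complete
networks ($D=1$) admit an $\tO(n^{1/3})$-round algorithm \cite{CKK15}. For $D\ge2$,
to the best of our knowledge, no $o(\sqrt n)$-round algorithm was known even for
reachability. There was also a reason to doubt that one exists. Chechik and Mukhtar
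\cite{CM19} proved that in Broadcast \congest, where a node sends the same message
to all its neighbors, reachability takes $\Omega(\sqrt{n/\log n})$ rounds already
for $D=2$. This leaves the question of whether, in the general model, exact SSSP
needs $n^{1/2-o(1)}$ rounds at some constant diameter.

\paragraph{Our Results:} We answer this question in the negative.

\begin{graybox}
\begin{thm}\label{thm:main}
For every constant $D\ge2$, there is a randomized \congest\ algorithm that w.h.p.\
solves exact SSSP in
\[ n^{\frac12-\frac1{8D+2}+o(1)} \]
rounds on every $n$-node network of diameter at most $D$.
\end{thm}
\end{graybox}

The usual approach samples a \emph{skeleton} of about $n/h$ nodes
\cite{UY91,Nan14} and explores $h$ hops from each of them. For $h\ll\sqrt n$ it
meets two obstacles: too many explorations cross the same edge, and too many
skeleton nodes have to announce their distances over a BFS tree.

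We handle the second obstacle with the key idea of \cite{KP21}: a connected set of
nodes gets a small diameter when it is given a random sample of the network's edges.
Their shortcuts cannot serve as a black box here, since one use costs nearly
$\sqrt n$ rounds and our searches have about $n^{1/4}$ sequential steps. We instead
color the edges randomly with a small number $x$ of colors and treat each color as a
\emph{channel}. This multiplies the throughput by $x$ at a latency of
$\tO(x^{(D-2)/2})$. The sets that we must serve overlap heavily and are revealed
online. We show that they can be pruned to connected sets of small overlap, by the
principle behind Cohen's least-element lists \cite{Coh97}, in batches as in
\cite{BGSS20}.

For the first obstacle we adapt the pivot decomposition of Fineman \cite{Fin18} and
Jambulapati, Liu and Sidford \cite{JLS19}, with the shrinking radii and look-ahead
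pivots of Cao, Fineman and Russell \cite{CFR20}. We apply it to the whole input graph
rather than to the skeleton, and a counting argument replaces the fringe subproblems
of those papers. The last step, from approximate to exact distances, follows
\cite{KS97,RHM23}. Apart from standard scheduling facts, the proof of
Theorem~\ref{thm:main} is self-contained. Together with the known lower bounds, it
gives the following.

\begin{graybox}
\begin{cor}\label{cor:main}
(1) For constant $D\ge4$, the randomized round complexity of exact SSSP in networks
of diameter at most $D$ is $n^{1/2-\Theta(1/D)}$.
(2) In networks of diameter $2$, reachability can be solved in $n^{4/9+o(1)}$
rounds, which is polynomially faster than is possible in Broadcast \congest.
\end{cor}
\end{graybox}

Two questions remain. We do not determine the constant hidden in $\Theta(1/D)$: the
upper and lower bounds leave a factor of about four. Our algorithm is also
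randomized, and we do not know a deterministic one that is as fast.

\section{The Hopset Algorithm}
We first describe a centralized construction that adds \emph{virtual arcs} to
$\vec G$, and then implement it distributively. The arcs of $\vec G$ are called
\emph{real}. Throughout, $n$ is sufficiently large and $c$ is a sufficiently large
constant. Until Section~\ref{sec:app} we assume that all real arcs have weight at
least $n^2$. Define
\[
y=n^{1/(8D+2)},\qquad T=y^{4D},\qquad h=\lceil y^{4D-2}\rceil,\qquad
x=\lceil y^4\rceil,\qquad \tau=\lceil y^{2D-4}\rceil .
\]
Our target is $\hO(T)$ rounds. The skeleton $S$ contains each node independently
with probability $c\log n/h$. W.h.p.\ $|S|\le N:=2cn\log n/h=\tO(Tx)$, and we assume
this from now on. The decomposition uses the parameters
\[
k=2^{\lceil\sqrt{\log n}\rceil},\quad \mu=4ck\log n,\quad q=4\sqrt\mu,\quad
J=\lfloor\log_k y^4\rfloor,\quad I=\lfloor\log_k T\rfloor,\quad
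N_i=\frac{2cN\log n}{k^i}.
\]
We have $0<J<I\le\sqrt{\log n}$, so $(q/\sqrt k)^I=n^{o(1)}$. Hence
\begin{equation}\label{eq:sizes}
q^J=\hO(y^2),\qquad q^I=\hO(y^{2D}),\qquad N_J=\hO(T),\qquad N_I=\hO(y^4).
\end{equation}
Finally, let
\[
B=hq^{J+8}+\tau q^{I+8}N_I,\qquad \epsilon=1/\log^4 n,\qquad
L=\lceil 5B/\epsilon\rceil,\qquad \rho_i=L/q^{i+4}.
\]
By \eqref{eq:sizes}, both $B$ and $L$ are $\hO(T)$. The \emph{cost} of a real arc is
$1$ and the cost of a virtual arc is $\tau$. For a \emph{scale} $\eta$, the
\emph{length} of an arc is
\[ \ell(e)=\cost(e)+\lceil w(e)/\eta\rceil . \]

\begin{graybox}
\textbf{Centralized Hopset Construction:} There are $\lceil\log n\rceil$ phases.
Each phase calls $\Refine(\eta)$ independently $\Theta(\log n)$ times for every power
of two $1\le\eta\le\poly(n)$. Arcs created in a phase become available when it ends.

\medskip\noindent
$\Refine(\eta)$: Let $\Gamma_{-4}$ consist of all real and available virtual arcs,
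with lengths $\ell$. For $0\le i<I$, let the set $Z_i$ of \emph{pivots} contain each
skeleton node independently with probability $p_i=k^{i+1}/N$. For all other $i$ let
$Z_i=\emptyset$. Write $d_i$ for the $\ell$-distance in $\Gamma_i$, which is infinite
for nodes outside $\Gamma_i$. For each \emph{level} $i=-4,\dots,I-1$:
\begin{enumerate}
\item From every $z\in Z_i\cup Z_{i+4}$ in $\Gamma_i$, run a forward and a backward
shortest path search in $\Gamma_i$ up to radius $\rho_i$.
\item For $z\in Z_{i+4}$ and $v\in S$ with $d_i(z,v)\le\rho_i$, create a \emph{star
arc} $(z,v)$ of weight $\eta d_i(z,v)$. Likewise create $(v,z)$, of weight
$\eta d_i(v,z)$, if $d_i(v,z)\le\rho_i$. We call $z$ the \emph{hub} of these arcs.
\item If $i=J$, let $F$ be $\Gamma_J$ without its virtual arcs, and let $d_F$ be its
$\ell$-distance. For $u,v\in S$ with $d_F(u,v)\le\rho_J$, create a \emph{dense arc}
$(u,v)$ of weight $\eta d_F(u,v)$.
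\item Draw $\theta_i$ uniformly from $[\rho_i/2,\rho_i]$. The \emph{label} of a node
$v$ is the pair of sets
\[ \{z\in Z_i: d_i(z,v)\le\theta_i\},\qquad \{z\in Z_i: d_i(v,z)\le\theta_i\}. \]
Obtain $\Gamma_{i+1}$ from $\Gamma_i$ by deleting the nodes whose two sets intersect
and the arcs whose endpoints have different labels.
\end{enumerate}
\end{graybox}

Since $w(e)\le\eta\ell(e)$, a virtual arc $(u,v)$ always has weight at least
$\dist(u,v)$. Call the nodes of $\Gamma_i$ that received the same labels at all
earlier levels a \emph{class}. Then $\Gamma_i$ is the union of the subgraphs of
$\Gamma_{-4}$ induced by the classes. There are $O(\log^3n)$ calls, and w.h.p.\ each
has $O(T)$ pivots, so there are $\tO(T)$ hubs in total.

\paragraph{The congestion argument.} We show that every level shrinks the
neighborhoods by a factor of $k$. The proof is a version of the ordering argument of
\cite{Fin18,JLS19}. A walk $Q$ in $\Gamma_i$ is \emph{hit} if some $z\in Z_i$
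satisfies both $d_i(z,Q)\le\theta_i$ and $d_i(Q,z)\le\theta_i$, where the distance to
or from $Q$ is the minimum over its nodes. Let
\[
U^-(Q)=\{u\in S: d_{i+1}(u,Q)\le\rho_{i+1}\},\qquad
U^+(Q)=\{u\in S: d_{i+1}(Q,u)\le\rho_{i+1}\}.
\]

\begin{lem}\label{lem:shrink}
Let $-4\le i<I$, and let $Q$ be a walk in $\Gamma_i$ with $\ell(Q)\le\rho_i/4$ that is
chosen independently of the sets $Z_j$, $j\ge i$. W.h.p., either $Q$ is hit, or each
of $U^-(Q)$ and $U^+(Q)$ has at most $N_{i+1}$ nodes, of which at most $\mu$ are in
$Z_{i+1}$ and at most $\mu k^4$ are in $Z_{i+5}$.
\end{lem}
\begin{proof}
By symmetry we consider only $U^-(Q)$. This set is independent of $Z_{i+1}$ and
$Z_{i+5}$, and $(k^{i+2}/N)N_{i+1}=\mu/2$. So the bounds on pivots follow from the
size bound and the Chernoff bound. The size bound is trivial for $i<0$. Assume
$i\ge0$, and condition on $\Gamma_i$, $Q$ and $\theta_i$.

Let $A=\{u\in S: d_i(u,Q)\le\rho_i/4\}\supseteq U^-(Q)$. For $u\in A$, let $\pi(u)$
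be the first position on $Q$ whose node is within distance $\rho_i/4$ from $u$. Every
node at position $\pi(u)$ or later is within distance $\rho_i/2\le\theta_i$ from $u$.
For $z,u\in A$, say that $z$ \emph{beats} $u$ if
\[
\text{(i) } d_i(u,z)\le\theta_i,\qquad\text{or}\qquad
\text{(ii) } d_i(z,u)>\theta_i\text{ and }\pi(z)\le\pi(u).
\]
Suppose that $u\in U^-(Q)$ is beaten by a pivot $z\in Z_i$. There is a node $v$ on
$Q$ with $d_{i+1}(u,v)\le\rho_{i+1}$. It has the same label as $u$ and appears at
position $\pi(u)$ or later. In case (ii) we would have
$d_i(z,v)\le\theta_i<d_i(z,u)$, contradicting the equality of labels. So (i) holds.
Then $d_i(v,z)\le\theta_i$, and since $z\in A$, the walk $Q$ is hit.

Thus, if $Q$ is not hit, no node of $U^-(Q)$ is beaten by a pivot. W.h.p.\ every node
that is beaten by at least $b=c\log n/p_i$ nodes is beaten by a pivot. Let $g$ be the
number of other nodes in $A$. Every node beats itself, and among any two nodes one
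beats the other. Hence $g(g+1)/2\le gb$, and $g\le2b=N_{i+1}$.
\end{proof}

A node is deleted exactly when it is hit as a one-node walk. This gives the next
corollary for $i>-4$, and for $i=-4$ it is immediate.

\begin{cor}\label{cor:balls}
W.h.p., for all $-4\le i\le I$, every node of $\Gamma_i$ has within distance $\rho_i$,
in each direction, at most $N_i$ skeleton nodes, at most $\mu$ nodes of $Z_i$ and at
most $\mu k^4$ nodes of $Z_{i+4}$. In particular, each node is reached by at most
$\nu:=4\mu k^4=n^{o(1)}$ searches per level.
\end{cor}

\paragraph{Distributed implementation.} We fix a BFS tree of $G$. By pipelining on
it, $a$ messages can be announced to all nodes in $O(a+D)$ rounds. The same time
suffices to compute and announce the minimum value for each of $a$ distinct keys
\cite{Pel00}. We also use random delays.

\begin{fact}[\cite{LMR94,Gha15}]\label{fact:delay}
Consider $\poly(n)$ algorithms, each started by one node and running for at most
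$\mathtt d$ rounds, that together send at most $\mathtt c$ messages over each edge.
If $\mathtt c$ and $\mathtt d$ are known, then w.h.p.\ all of them can be executed in
$\tO(\mathtt c+\mathtt d)$ rounds.
\end{fact}

The weight of a star arc is stored at the endpoint that the hub's search reached. To
store the dense arcs of a graph $F$, every node $v$ of $F$, whether in $S$ or not,
keeps a \emph{list} of the nodes $u\in S$ with $d_F(u,v)\le\rho_J$, together with
these distances. It keeps a second list for the opposite direction, and copies of the
lists of its neighbors in $G$. Each list has at most $N_J$ entries by
Corollary~\ref{cor:balls}. The lists are computed by a BFS from every skeleton node,
in which an arc $e$ takes $\ell(e)$ steps. By Fact~\ref{fact:delay}, Step 3 therefore
takes $\tO(L+N_J)=\hO(T)$ rounds.

Steps 2 and 4 are local once Step 1 is done and $\lfloor\theta_i\rfloor$ has been
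announced. The difficulty is Step 1, where the searches have to follow dense arcs. We
need the following form of the shortcuts of \cite{KP21}, which we prove in
Section~\ref{sec:channels}.

\begin{thm}\label{thm:channel}
Let $C\subseteq V$ induce a connected subgraph of $G$. Give every edge of $G$ an
independent uniform color in $\{1,\dots,x\}$. Let $H$ consist of the edges of one
fixed color and all edges with an endpoint in $C$. W.h.p., any two nodes of $C$ are
at distance at most $\Lambda=O((x\log n)^{(D-2)/2})$ in $H$.
\end{thm}
Our parameters are chosen so that $\Lambda=\tO(\tau)$.

\medskip\noindent\textbf{Answering nearest-source queries.} Fix a graph $F$ from an
earlier call. We describe the forward direction; the backward one is symmetric. A
\emph{query} is a set $A\subseteq S\cap V(F)$ with an $O(\log n)$-bit name known to
its members. It is \emph{answered} when every node $v$ with $d_F(A,v)\le\rho_J$ knows
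this value. Each member of $A$ independently draws a \emph{batch} in
$\{0,\dots,\lceil\log n\rceil\}$, with
$\Pr[\text{batch}\le j]=2^{j-\lceil\log n\rceil}$. The \emph{cluster} of $u\in A$ is
\[
C(u)=\{v:\ d_F(u,v)\le\rho_J,\ \text{ and } d_F(u,v)<d_F(u',v)
\text{ for all $u'\in A$ in earlier batches}\}.
\]

\begin{lem}\label{lem:query}
(1) Every cluster $C(u)$ contains $u$ and is connected in $G$.
(2) W.h.p., every node lies in $O(\log^2n)$ clusters of a given query.
(3) Consider queries of total size $a$, and suppose that every node lies in at most
$b$ of their clusters, where $b$ is known. W.h.p., they can all be answered in
$\tO(a/x+b+\tau)$ rounds.
\end{lem}
\begin{proof}
(1) Lengths are positive, so $u\in C(u)$. Let $v\in C(u)$, and let $v'$ lie on a
shortest $u$-$v$ path in $F$. If some $u'$ of an earlier batch had
$d_F(u',v')\le d_F(u,v')$, it would also have $d_F(u',v)\le d_F(u,v)$. Hence the whole
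path lies in $C(u)$, and it runs along edges of $G$.

(2) Batch $0$ has $O(\log n)$ members w.h.p. For $j\ge1$, condition on the set of
members whose batch is at most $j$, and sort them by their distance to $v$. Each of
them has a batch smaller than $j$ independently with probability $1/2$. Only those
that precede the first such member can have a batch-$j$ cluster containing $v$.
W.h.p.\ there are $O(\log n)$ of these.

(3) We compute $a$ on the BFS tree and process the batches in order, for all queries
together. We maintain that each node knows, for itself and its neighbors and for each
query, the distance from the members of the earlier batches whenever it is at most
$\rho_J$. Given a query name and a member $u$ of the current batch, a node can then
decide from the lists whether it, or any given neighbor, is in $C(u)$.

For each batch, color the edges of $G$ afresh with $x$ colors. Each member $u$ creates
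a token with the query name, its own identifier and an independent random color. The
token is flooded for $\Lambda$ hops over the edges that have its color or have an
endpoint in $C(u)$. By (1) and Theorem~\ref{thm:channel}, w.h.p.\ it reaches all of
$C(u)$. An edge is used by at most $2b$ tokens because of its endpoints, and w.h.p.\ by
$O(a/x+\log n)$ tokens because of its color. By Fact~\ref{fact:delay}, the floods take
$\tO(a/x+b+\Lambda)$ rounds. Now every node whose distance was improved by this batch
knows the new value. It tells its neighbors in $O(b)$ rounds, which restores the
invariant.
\end{proof}

\noindent\textbf{Running the searches.} We can now implement Step 1.

\begin{lem}\label{lem:search}
W.h.p., the searches of one level can be executed in $\hO(T)$ rounds, so that every
node learns its exact distance in each search that reaches it. The same holds for a
single search of radius $L$ in $\Gamma_{-4}$ that starts from an arbitrary set of nodes
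with non-negative integer initial values.
\end{lem}
\begin{proof}
A class is described by its sequence of labels, which takes $n^{o(1)}$ words by
Corollary~\ref{cor:balls}. We first announce the classes of all hubs and all sources,
in $\hO(T)$ rounds. Each node then knows whether it, or any given hub, lies in the class
of a given search. Nodes outside that class only relay messages.

We describe forward searches. A search $\sigma$ simulates Dijkstra's algorithm in time
steps $t=0,\dots,L$. A node is \emph{settled} at time $t$ if the least \emph{offer} it
has received equals $t$ and is within the radius. Initial values count as offers. A node
$u$ settled at time $t$ generates the offer $t+\ell(u,v)$ for each arc $(u,v)$. Distances
are exact provided that every node gets its least offer before the time equal to that
offer.

Group the time steps into $R=\lceil(L+1)/\tau\rceil$ \emph{windows} of $\tau$ steps.
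Virtual arcs have length at least $\tau$, so their offers can be delivered between
windows. Each search is delayed by an independent uniform number of windows in
$\{0,\dots,R-1\}$, and the delays are announced. All searches then advance together
through $2R$ global windows. Note that $R\tau=\hO(T)$.

\emph{Real arcs.} Offers are sent directly. A time step takes $O(\nu)$ rounds, so the
total is $O(R\tau\nu)=\hO(T)$.

\emph{Star arcs.} When a hub $z$ is settled by $\sigma$ at time $t$, it announces
$(\sigma,z,t)$ after the window. This delivers the offers of all star arcs that leave
their hub $z$. For an arc that enters its hub $z$, the tail holds the offer until just
before the window containing its value. It discards the offer if the value exceeds the
radius, if $z$ is outside the class, or if the key $(\sigma,z)$ has been announced with a
smaller value. The minimum of the remaining offers is computed and announced for each
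key. A key $(\sigma,z)$ is announced at most twice, and only if $\sigma$ reaches $z$.
There are $\tO(T)$ hubs, so the total is $\tO(T\nu+RD)=\hO(T)$.

\emph{Dense arcs.} We treat each of the $O(\log^3n)$ graphs $F$ separately. For each
search $\sigma$ and each time $t$ in its last window, we issue the query consisting of the
skeleton nodes of $F$ settled by $\sigma$ at time $t$. The length of a dense arc $(u,v)$
is a known non-decreasing function of $d_F(u,v)$. The answer therefore gives each skeleton
node its least offer from this query.

The queries are determined by $\Gamma_i$ and the sources. They do not depend on batches,
colors or delays. Over all windows their sizes sum to at most $N\nu$. To bound the
overlap, fix a node $v$ and all batch choices. By Lemma~\ref{lem:query}(2), one window of
one search puts $v$ in $O(\tau\log^2n)$ clusters. Over all windows and searches, $v$ lies
in at most $N_J\nu$ clusters, since it can only belong to clusters of nodes on its list.
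Thus, over the random delays, the number of clusters containing $v$ in a given global
window is a sum of independent terms, each $O(\tau\log^2n)$, with mean at most $N_J\nu/R$.
By the Chernoff bound it is w.h.p.\ at most $b=\tO(N_J\nu/R+\tau)$. Summing
Lemma~\ref{lem:query}(3) over the $2R$ windows gives
\[ \tO(N\nu/x+N_J\nu+R\tau)=\hO(T). \]

Backward searches are symmetric. For the single search in $\Gamma_{-4}$ there is only one
class, and the same proof applies.
\end{proof}

There are $O(\log^3n)$ calls with $I+4$ levels each, so w.h.p.\ the whole construction takes
$\hO(T)$ rounds.

\section{Dilation Argument}\label{sec:dil}
This section proves two distance bounds. Section~\ref{sec:channels} proves
Theorem~\ref{thm:channel}, which concerns the network. Sections~\ref{sec:pieces}
and~\ref{sec:routes} prove the following guarantee for the hopset.

\begin{thm}\label{thm:hopset}
W.h.p., for all $u,v\in S$ with $\dist(u,v)<\infty$, there is a $u$-$v$ walk of real and
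virtual arcs with cost at most $B$ and weight at most $(1+O(\epsilon\log n))\dist(u,v)$.
\end{thm}

\paragraph{High-Level Description of the Argument.} For the channels, a node can move one
step closer to any target by visiting $\tO(x)$ disjoint balls, since one of them will have a
sampled edge in the right direction. Two nodes that approach each other in this way meet after
about $D/2$ steps each.

For the hopset, we show that one call halves the cost of a walk of cost $2B$. The levels cut
the walk into pieces, and about $q^i\approx k^{i/2}$ pieces remain at level $i$. Star arcs
bypass the pieces that are hit. Dense arcs replace the real arcs inside the level-$J$ pieces,
so only about $hq^J$ real arcs remain. Each level-$I$ piece has at most $N_I$ skeleton nodes, so
only about $q^IN_I$ virtual arcs remain. These are the two terms of $B$.

\subsection{Random Channels}\label{sec:channels}
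The argument is that of Kogan and Parter \cite{KP21}, with disjoint balls in place of their
walks in shortcut trees. A related level-by-level argument appears in \cite{CPT20}.

Let $p=1/(Dx)$. A \emph{sample} contains each edge of $G$ independently with probability $p$. By
coupling, we may assume that the fixed color class contains $D$ independent samples. Let $H_0$
consist of the edges with an endpoint in $C$. Set $t=\lceil c\log n/p\rceil$, $r_1=1$ and
$r_{j+1}=t(2r_j+1)$. Note that in any graph containing $H_0$, the distances from a node of $C$ to
the nodes of $C$ form an interval of integers, because $C$ is connected.

\begin{lem}\label{lem:descent}
Fix a graph $H'$ with $H_0\subseteq H'\subseteq G$, and a set $Y\subseteq V$ with
$\dist_G(v,Y)\le b$ for all $v\in C$. Add $j-1$ independent samples to $H'$, where $1\le j\le D$.
W.h.p., for every $v\in C$, the ball of radius $r_j$ around $v$ in the resulting graph contains
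either all of $C$ or a node $z$ with $\dist_G(z,Y)\le\max\{b-j,0\}$.
\end{lem}
\begin{proof}
For $j=1$ the ball contains all neighbors of $v$ in $G$. Suppose that the claim holds for $j$ in
the graph $H''$ obtained from $j-1$ samples. Fix $v\in C$ whose ball of radius $r_{j+1}$ in $H''$
does not contain $C$. Choose nodes of $C$ at distances $i(2r_j+1)$ from $v$ in $H''$, for
$0\le i<t$. Their balls of radius $r_j$ are disjoint and lie within distance $r_{j+1}-1$ of $v$, so
none of them contains $C$. They therefore contain $t$ distinct nodes $z_i$ with
$\dist_G(z_i,Y)\le\max\{b-j,0\}$.

If some $z_i$ is in $Y$, we are done. Otherwise, choose for each $z_i$ an edge of $G$ to a node
closer to $Y$. These $t$ edges are distinct. The next sample contains one of them with probability
$1-(1-p)^t$, that is, w.h.p.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:channel}]
Let $a=\lfloor D/2\rfloor$ and $r=r_a=O(t^{a-1})$. If at any stage a ball of radius $r$ around a node
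of $C$ contains $C$, we are done. Assume that this does not happen.

Add $a-1$ samples to $H_0$ to obtain $H_1$, and let $Y_u$ be the ball of radius $r$ around $u\in C$ in
$H_1$. Apply Lemma~\ref{lem:descent} with $Y=\{v\}$ and $b=D$, for every $v\in C$. It shows that
$\dist_G(v,Y_u)\le D-a$ for all $u,v\in C$. Condition on $H_1$, add $a-1$ new samples to obtain $H_2$,
and apply the lemma with $Y=Y_u$ and $b=D-a$, for every $u\in C$. W.h.p., for all $u,v\in C$, the balls
of radius $r$ around $u$ and $v$ in $H_2$ are at distance at most $D-2a$ in $G$. If $D$ is even, they
intersect, and $\dist_H(u,v)\le2r=O(t^{(D-2)/2})$.

Let $D$ be odd and $g=\lceil\sqrt t\rceil$, and suppose that $\dist_{H_2}(u,v)\ge2g(2r+1)$. Choose nodes
of $C$ at distances $i(2r+1)$ from $u$ in $H_2$, for $0\le i<g$, and do the same for $v$. The $2g$ balls
of radius $r$ around these nodes are disjoint. Each ball near $u$ is joined to each ball near $v$ by an
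edge of $G$, which gives $g^2\ge t$ distinct edges. One more sample contains one of them w.h.p. In all
cases $\dist_H(u,v)\le2g(2r+1)=O(t^{(D-2)/2})$, and we have used at most $2a-1\le D$ samples.
\end{proof}

\subsection{Routes and Pieces}\label{sec:pieces}
\begin{defn}[Route]
A \emph{fast link} is a virtual arc. A \emph{slow link} is a path of at most $h$ real arcs between two
skeleton nodes. A \emph{route} is a walk given as a concatenation of links, and the endpoints of its
links are its \emph{joints}. A single skeleton node is also a route.
\end{defn}

Fix a call $\Refine(\eta)$ and, before its random choices, a route $P$ in $\Gamma_{-4}$ with distinct
joints and $\ell(P)\le L$. We define subroutes of $P$ called \emph{pieces}. A level-$i$ piece will be a
walk in $\Gamma_i$ of length at most $\rho_i/4$.

To \emph{chop} a route at level $i$, collect links from its start as long as their total length is at
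most $\rho_i/4$. Cut out the first link that would exceed this bound, and continue from its last node. We
call these \emph{length cuts}. The level-$(-4)$ pieces are obtained by chopping $P$ at level $-4$.

Let $Q$ be a level-$i$ piece with $i<I$. If $Q$ is hit, it has no children. Otherwise none of its nodes is
deleted. We cut out every link of $Q$ that contains an arc whose endpoints have different labels, and chop
the remaining subroutes at level $i+1$. The results are the \emph{children} of $Q$, and they are the
level-$(i+1)$ pieces.

Let $m_i$ be the number of level-$i$ pieces. Every cut link is immediately followed by a piece, so at most
$m_i$ links are cut in forming level $i$.

\begin{lem}\label{lem:pieces}
With probability at least $1/2$, we have $m_i\le q^{i+7}$ for all $-4\le i\le I$, and
Corollary~\ref{cor:balls} holds.
\end{lem}
\begin{proof}
Put $X_i=L/\rho_i=q^{i+4}$. Let $\lambda_i$ be the number of length cuts made in forming level $i$. Each
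such cut, together with the piece before it, has length more than $\rho_i/4$. Hence $\lambda_i\le4X_i$.

The level-$i$ pieces depend only on earlier levels, so Lemma~\ref{lem:shrink} applies to all of them. We
ignore the event that this lemma or Corollary~\ref{cor:balls} fails. All our counts are at most $\poly(n)$,
so this changes the expectations below by $o(1)$.

A level-$i$ label consists of two \emph{bits} for each $z\in Z_i$, one for each direction. An \emph{escape}
is a change of a bit along an arc $(u,v)$ of a level-$i$ piece, of one of the forms
\[
d_i(z,u)\le\theta_i<d_i(z,v)\qquad\text{or}\qquad d_i(v,z)\le\theta_i<d_i(u,z).
\]
Of any two consecutive changes of a bit along a piece, one is an escape. Let $e_i$ be the number of escapes
at level $i$. Condition on $\Gamma_i$, its pieces and $Z_i$. By the triangle inequality, each form has
probability at most $2\ell(u,v)/\rho_i$ over $\theta_i$. For a given arc, each form is possible for at most
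$\mu$ pivots, by Corollary~\ref{cor:balls}. Thus $\mathbb E[e_i]\le4\mu X_i$.

We next count the label changes on the level-$(i+1)$ pieces, for $i\le I-2$. Let $Q$ be a level-$i$ piece that
is not hit. Let $e(Q)$ be its number of escapes, and let $\lambda(Q)$ be the number of length cuts made in
forming its children. Consider the children with one given level-$i$ label. Between two consecutive ones, either
there is a length cut, or some bit changes and changes back, which includes an escape. So there are at most
$1+e(Q)+\lambda(Q)$ such children.

A level-$(i+1)$ bit of a pivot $z$ can change along a child $Q'$ of $Q$ only if $z$ is within distance
$\rho_{i+1}$ of $Q'$ in $\Gamma_{i+1}$, in the direction of the bit. In that case $z$ lies in $U^-(Q)$ or
$U^+(Q)$, respectively, and has the same level-$i$ label as $Q'$. By Lemma~\ref{lem:shrink}, there are at most
$2\mu(1+e(Q)+\lambda(Q))$ such pairs of a child and a bit. For each pair, the number of changes is at most one
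plus twice the number of its escapes. Every cut adds one piece, and therefore
\[
m_{i+2}\le m_{i+1}+2\mu\,(m_i+e_i+\lambda_{i+1})+2e_{i+1}+\lambda_{i+2}.
\]

We claim that $\mathbb E[m_i]\le\mu X_i$. This holds for the first two levels, since $m_{-4}\le5$ and
$m_{-3}\le5+4q$. By induction and $q^2=16\mu$,
\[
\frac{\mathbb E[m_{i+2}]}{X_{i+2}}\le
\frac{\mu}{q}+\frac{2\mu\cdot5\mu}{q^2}+\frac{8\mu}{q}+\frac{8\mu}{q}+4+o(1)
=\Big(\frac58+o(1)\Big)\mu\le\mu .
\]
By Markov's inequality, $\Pr[m_i>q^{i+7}]\le1/(16q)$. There are $I+5=o(q)$ levels, so a union bound completes
the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:hopset}}\label{sec:routes}
\begin{lem}\label{lem:refine}
Let $P$ be a route as above. With probability at least $1/2$, after the call there is a route with the same
endpoints, cost at most $B$ and weight at most $\eta(\ell(P)+B)$.
\end{lem}
\begin{proof}
Assume the conclusion of Lemma~\ref{lem:pieces}. Suppose that a level-$j$ piece $Q$ is hit by $z\in Z_j$, so
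$0\le j<I$. \emph{Mark} its ancestor $\widehat Q$ at level $j-4$, and let $\widehat Q$ run from $u$ to $v$. We can
follow $\widehat Q$ from $u$ to a node of $Q$, go to $z$, return to a node of $Q$, and follow $\widehat Q$ to $v$. As
$\Gamma_j\subseteq\Gamma_{j-4}$, this gives
\[
d_{j-4}(u,z)+d_{j-4}(z,v)\le\ell(\widehat Q)+\ell(Q)+2\rho_j\le\ell(\widehat Q)+3\rho_j\le\rho_{j-4}.
\]
Hence level $j-4$ created star arcs $(u,z)$ and $(z,v)$ of total weight at most $\eta(\ell(\widehat Q)+3\rho_j)$.

We modify $P$ in two steps. First, replace every marked piece that has no marked ancestor by its two star arcs. These
pieces are disjoint and cover all pieces that are hit. Second, replace every remaining slow link that lies in a level-$J$
piece by the dense arc between its endpoints. This arc exists because the link is a path in $F$ of length at most $\rho_J$,
and its weight is at most $\eta$ times the length of the link.

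Every link that we keep also has weight at most $\eta$ times its length. So the new weight exceeds $\eta\ell(P)$ by at most
\[
\eta\sum_{j=0}^{I-1}3\rho_j\,m_{j-4}\le\eta\cdot\frac{3IL}{q}\le\eta B,
\]
where we used $L=O(B\log^4n)$ and $q\ge2^{\sqrt{\log n}/2}$.

It remains to bound the cost. A link of $P$ that survives the first step was either cut at some level or lies in a level-$I$
piece. A slow link that survives both steps was cut in forming some level $i\le J$. So the new route has at most
$\sum_{i\le J}m_i\le q^{J+8}$ slow links. The joints of a level-$I$ piece are distinct skeleton nodes within distance $\rho_I$
from its first node, so the piece has at most $N_I$ links. Counting star arcs, cut links and links of level-$I$ pieces, the new
route has at most
\[ 3\sum_{i\le I}m_i+m_IN_I\le q^{I+8}N_I \]
links in all. Its cost is at most $hq^{J+8}+\tau q^{I+8}N_I=B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hopset}]
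For distinct $u,v\in S$, let $w_j(u,v)$ be the least weight of a $u$-$v$ route made of at most $2^j$ slow links. We show that
w.h.p., after phase $j$, there is a $u$-$v$ route of cost at most $B$ and weight at most $(1+5\epsilon)^jw_j(u,v)$, whenever
this is finite. For $j=0$ this holds because $h\le B$.

For $j\ge1$, split an optimal route into two parts of at most $2^{j-1}$ links, apply the induction hypothesis to each, and
remove the cycles between repeated joints. The result is a route $P$ of cost at most $2B$ and weight
$W\le(1+5\epsilon)^{j-1}w_j(u,v)$. Since $B/\epsilon\le n^2\le W\le\poly(n)$, some scale satisfies
$\epsilon W/(2B)<\eta\le\epsilon W/B$. At this scale
\[ \ell(P)\le W/\eta+2\cost(P)\le W/\eta+4B\le L. \]
By Lemma~\ref{lem:refine}, w.h.p.\ one of the $\Theta(\log n)$ calls at this scale gives a route of cost at most $B$ and weight
at most $W+5\eta B\le(1+5\epsilon)W$. A union bound over the pairs completes the induction.

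Finally, fix a shortest path in $\vec G$ for every ordered pair of nodes that has one. W.h.p., any $h$ consecutive nodes on any
of these paths include a skeleton node. The fixed path between two skeleton nodes is then a route of fewer than $n$ slow links,
so $w_{\lceil\log n\rceil}(u,v)=\dist(u,v)$.
\end{proof}

\section{Applications to Distributed Shortest Paths}\label{sec:app}
We now allow arbitrary non-negative weights. We first compute approximate distances from many sources with offsets.

\begin{lem}\label{lem:approx}
Let each node $u$ hold an offset $o(u)$, which is either $\infty$ or an integer in $[0,\poly(n)]$. Let
$d(v)=\min_u(o(u)+\dist(u,v))$, and let $1\le W\le\poly(n)$ be known. W.h.p., in $\hO(T)$ rounds every node $v$ computes
$g(v)\in\mathbb Z\cup\{\infty\}$ such that $g(v)\ge d(v)$, and $g(v)\le d(v)+W/\log^2n$ whenever $d(v)\le W$.
\end{lem}
\begin{proof}
Replace each weight $w(e)$ by $n^4w(e)+n^2$, multiply the offsets by $n^4$, and let $W'=n^4W$. The new value $d'(v)$ lies in
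$[n^4d(v),\,n^4d(v)+n^3]$. Build the hopset and choose a power of two $\eta$ with $\epsilon W'/(2B)<\eta\le\epsilon W'/B$. By
Lemma~\ref{lem:search}, we can run one search of radius $L$ over all real and virtual arcs at scale $\eta$, with initial values
$\lceil n^4o(u)/\eta\rceil$. If $v$ is settled at time $t$, it outputs $g(v)=\lfloor\eta t/n^4\rfloor$. Otherwise it outputs
$\infty$. Since $\eta t\ge d'(v)$ and $d(v)$ is an integer, $g(v)\ge d(v)$.

Suppose that $d(v)\le W$, and take the fixed shortest path to $v$ from a node attaining $d'(v)$. If it meets $S$, apply
Theorem~\ref{thm:hopset} between its first and last skeleton nodes. In either case we obtain a walk of cost at most $B+2h\le3B$.
Its offset plus its weight is at most $n^4d(v)+O(\epsilon\log n)W'\le2W'$. Its initial value plus its length exceeds this
quantity divided by $\eta$ by at most $7B$, and so is at most $4B/\epsilon+7B\le L$. Thus $v$ is settled at a time $t$ with
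$\eta t\le n^4d(v)+O(\epsilon\log n)W'$. The lemma follows as $\epsilon=1/\log^4n$.
\end{proof}

Let $U=\poly(n)$ bound all finite distances. With $W=U$, offset $0$ at $s$ and $\infty$ elsewhere, Lemma~\ref{lem:approx} solves
reachability. We may therefore remove the unreachable nodes from $\vec G$; they remain in the network. The next lemma is the
smoothing step of Rozho\v{n} et al.\ \cite{RHM23}, which we prove in the form that we need.

\begin{lem}\label{lem:smooth}
With $O(\log n)$ applications of Lemma~\ref{lem:approx}, one can compute integers $\phi(v)$ such that $\phi(s)=0$,
$\phi(v)\ge\dist(s,v)/2$ for all $v$, and $\phi(v)\le\phi(u)+w(u,v)$ for all arcs $(u,v)$.
\end{lem}
\begin{proof}
Choose an integer $M=O(\log n)$ with $2^{M-1}\ge MU$, and let $\alpha_j=M+j$ and $\delta_j=2^{M-1-j}$. We compute integer
functions $f_0,\dots,f_M$ such that, for all $u$ and $v$,
\begin{equation}\label{eq:smooth}
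f_j(s)=0,\qquad f_j(v)\ge M\dist(s,v),\qquad f_j(v)\le f_j(u)+\alpha_j\dist(u,v)+\delta_j .
\end{equation}
Start with $f_0(v)=MU$ for $v\ne s$. Given $f_j$ with $j<M$, let $f^*(v)=\min_u(f_j(u)+\alpha_{j+1}\dist(u,v))$. This function
satisfies \eqref{eq:smooth} with slope $\alpha_{j+1}$ and no additive term. It therefore suffices to compute an integer function
$f_{j+1}$ with $f_{j+1}(s)=0$ and $f^*\le f_{j+1}\le f^*+\delta_j/2$.

Let $u$ attain $f^*(v)$. Comparing $f^*(v)\le f_j(v)$ with \eqref{eq:smooth} gives $\dist(u,v)\le\delta_j$. Let $z$ lie on a shortest
$u$-$v$ path. Then $f_j(z)\ge f_j(u)$ by the choice of $u$, and $f_j(z)\le f_j(u)+\omega$ by \eqref{eq:smooth}, where
$\omega=2M\delta_j$. So for some integer $a$, the whole path lies in the \emph{slice} $\{z: a\omega\le f_j(z)<(a+2)\omega\}$.

The slices with even $a$ partition the nodes, and so do those with odd $a$. For each parity, keep only the arcs inside slices and
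multiply their weights by $\alpha_{j+1}$. Give each node $z$ in slice $a$ the offset $f_j(z)-a\omega$, apply Lemma~\ref{lem:approx}
with $W=2\omega$, and add $a\omega$ back. Both results at $v$ are at least $f^*(v)$. One of them is at most
$f^*(v)+2\omega/\log^2n\le f^*(v)+\delta_j/2$. We let $f_{j+1}(v)$ be the smaller one, and set $f_{j+1}(s)=0$.

Since $\delta_M=1/2$, integrality gives $f_M(v)\le f_M(u)+2Mw(u,v)$ for every arc. Take $\phi=\lceil f_M/(2M)\rceil$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use scaling \cite{KS97}. Compute $\phi$ by Lemma~\ref{lem:smooth}, and replace $w(u,v)$ by $w(u,v)+\phi(u)-\phi(v)$. The new weights
are non-negative integers, and the new distance to $v$ is $\dist(s,v)-\phi(v)\le\dist(s,v)/2$. After $\lfloor\log U\rfloor+1$
repetitions all distances are zero, and the sum of the values $\phi(v)$ is the original distance. No weight ever exceeds its original
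value by more than $U$. We apply Lemma~\ref{lem:approx} $O(\log^2n)$ times, which takes $\hO(T)=n^{1/2-1/(8D+2)+o(1)}$ rounds.

To obtain a tree as well, run the algorithm with the positive weights $nw(e)+1$. Dividing by $n$ and rounding down recovers the original
distances. Each reachable node other than $s$ takes as its parent the tail of an incoming arc that attains its modified distance.
\end{proof}

\begin{fact}\label{fact:lower}
(1) \cite{DHK12} For every even constant $D\ge4$, randomized \congest\ algorithms for weighted SSSP require
$\widetilde\Omega(n^{1/2-1/(2D-2)})$ rounds on networks of diameter $D$.
(2) \cite{CM19} Randomized Broadcast \congest\ algorithms for single-source reachability require $\Omega(\sqrt{n/\log n})$ rounds on
networks of diameter $2$.
\end{fact}
Corollary~\ref{cor:main} is now immediate from Theorem~\ref{thm:main} and Fact~\ref{fact:lower}, where for odd $D$ we use the lower bound
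for $D-1$.

\end{document}
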